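# Gaussian fluctuations for three-dimensional Coulomb gases in a random background at any temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear statistics of Coulomb gases in dimension $d\ge3$, at an arbitrary fixed temperature, in a background which is only assumed to be bounded above and below. We prove that at mesoscopic and macroscopic scales the fluctuations are the sum of a Gaussian free field term and an asymptotically independent remainder. In dimension three, we show that the remainder vanishes as soon as the background has an i.i.d. random component, however weak. This gives a quenched central limit theorem and perfect screening at every temperature, with no hypothesis on phase transitions or on the decay of correlations. The gas without disorder is covered by the first result but not by the second. The proof combines the local laws of Armstrong and Serfaty with a version of Stein's method in which single particles make long jumps.

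## 1. Introduction

### 1.1. Statement of the problem

Let $d\ge 3$ and $\mathsf g(x)=|x|^{2-d}$, so that $-\Delta \mathsf g=\mathsf c_d\delta_0$. We measure lengths in units of the interparticle distance. The energy of $N$ charges $X=(x_1,\dots,x_N)$ in a background of density $\mu$ and total mass $N$ is

$$\mathsf F(X,\mu)=\frac12\sum_{i\ne j}\mathsf g(x_i-x_j)-\sum_i \mathsf g*\mu(x_i)+\frac12\iint \mathsf g(x-y)\,d\mu(x)\,d\mu(y),$$

and the Gibbs measure at inverse temperature $\beta>0$ is

$$d\mathbb P(X)=\frac1Z\,e^{-\beta\mathsf F(X,\mu)}\prod_{i=1}^N\rho(x_i)\,dx_i. \tag{1.1}$$

The reference density $\rho$ describes the confinement. If $\rho$ is the indicator of a box, (1.1) is the jellium. If $\rho=\mu$ is the blown-up thermal equilibrium measure of a potential $V$, it is the Coulomb gas confined by $V$; see [AS, Section 2.1]. We write $\langle\cdot\rangle$ for expectation under $\mathbb P$, and we also denote by $X$ the measure $\sum_i\delta_{x_i}$.

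Given a nonzero $\varphi\in C^3_c(B_1)$ and a scale $R$, we set

$$\varphi_R(x)=R^{1-\frac d2}\varphi(x/R),\qquad Y=\int\varphi_R\,dX-\Big\langle\int\varphi_R\,dX\Big\rangle,\qquad v=\frac1{\mathsf c_d}\int|\nabla\varphi|^2 .$$

The expected behavior is that $Y$ becomes Gaussian with variance $v/\beta$ as $R\to\infty$. This says that the electric potential converges to a Gaussian free field. The value of the variance is the Stillinger–Lovett sum rule [SL, Ma], which expresses that the gas is a conductor.

In dimension two, for smooth backgrounds, this central limit theorem was proved in [RV, AHM] for $\beta=2$ and in [LS, BBNY] for all $\beta$. Extending it to higher dimension was a main motivation for the local laws and the free energy expansion of [AS]. That program was pursued in [Se], where the theorem is obtained in dimension $d\ge3$ conditionally on a no-phase-transition hypothesis and on a sufficiently precise error rate for the free energy. Screening is also known in weak coupling regimes [BF, Im], and exponential decay of correlations was recently proved for the planar gas at high temperature [BL]. We know of no central limit theorem in dimension three which holds at an arbitrary fixed temperature.

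The proofs of [LS, BBNY, Se] transport the particles along a smooth vector field. They therefore need a background which varies slowly at the microscopic scale. The local laws of [AS] do not: they hold for any density bounded above and below. In this paper we study the fluctuations in that generality. It includes crystal fields, and it includes the random backgrounds created by frozen impurities, as in the Coulomb glass [ES].

### 1.2. Statement of main results

Throughout the paper $\beta>0$ and $\Lambda\ge1$ are fixed, and $\square_L$ is the cube of side $L$ centered at the origin. We assume that $\rho$ and $\mu$ are measurable and satisfy

$$\int\mu=N,\qquad 0\le\rho\le\Lambda,\qquad \Lambda^{-1}\rho\le\mu\le\Lambda\rho\quad\text{in }\mathbb R^d, \tag{1.2}$$

$$\rho\ge\Lambda^{-1}\ \text{ in }\square_L,\qquad L\ge\Lambda^{-1}N^{1/d},\qquad R\le L/40. \tag{1.3}$$

Limits are taken as $R\to\infty$, with $N,L,\rho,\mu$ varying arbitrarily subject to (1.2)–(1.3). Thus $R$ may be macroscopic, or may diverge as slowly as we wish.

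We now add disorder. Let $Q_z=z+[0,1)^d$ and $\mathcal Z=\{z\in\mathbb Z^d:Q_z\subset\square_L\}$. Let $(\xi_z)_{z\in\mathcal Z}$ be i.i.d., with an absolutely continuous density $\pi$ supported in $[-1,1]$ and of finite Fisher information $I=\int(\pi')^2/\pi$. For $0<\sigma\le(4\Lambda^2)^{-1}$ we define

$$\mu^\xi=\mu+\sigma\sum_{z\in\mathcal Z}(\xi_z-\bar\xi)\mathbf 1_{Q_z}, \tag{1.4}$$

where $\bar\xi$ is the empirical mean of the $\xi_z$, subtracted to preserve neutrality. Let $\mathbb P_\xi$ be the measure (1.1) with $\mu^\xi$ in place of $\mu$ and the same $\rho$. Under $\mathbb P_\xi$, the variable $Y$ is centered by its $\mathbb P_\xi$-mean. We write $\mathbb E$ for the average over $\xi$ and $d_2$ for the quadratic Wasserstein distance.

**Theorem 1** (Quenched central limit theorem). *Let $d=3$ and let $\beta>0$ be arbitrary. Assume (1.2)–(1.3), and assume that $\sigma$ is fixed or, more generally, that $\sigma\sqrt R\to\infty$. Then*

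$$\mathbb E\Big[d_2\big(\mathrm{Law}_{\mathbb P_\xi}(Y),\,\mathcal N(0,v/\beta)\big)^2\Big]\to0\qquad\text{and}\qquad \mathbb E\,\Big|\mathrm{Var}_{\mathbb P_\xi}(Y)-\frac v\beta\Big|\to0 .$$

*Moreover $|\mathbb E\,\mathrm{Var}_{\mathbb P_\xi}(Y)-v/\beta|\le C/(\sigma\sqrt R)$, where $C$ depends only on $\beta,\Lambda,\varphi$ and $I$.*

The main step is a deterministic result, valid in every dimension $d\ge3$ and for every background.

**Theorem 2** (The Gaussian free field component). *Let $d\ge3$ and let $\beta>0$ be arbitrary. Assume (1.2)–(1.3). Under $\mathbb P$ one can write $Y=G+W$, where $G$ and $W$ are centered functions of the configuration, in such a way that the following holds as $R\to\infty$, uniformly in $N,L,\rho,\mu$.*

1. *(Gaussianity and independence) For all $t,u\in\mathbb R$,*
$$\big\langle e^{\mathrm i(tG+uW)}\big\rangle-e^{-vt^2/(2\beta)}\big\langle e^{\mathrm iuW}\big\rangle\to0 .$$
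2. *(Second moments) $\langle G^2\rangle\to v/\beta$ and $\langle GW\rangle\to0$.*

*In particular,*

$$\mathrm{Var}(Y)\ge\frac v\beta-o(1),\qquad d_2\big(\mathrm{Law}(Y),\mathcal N(0,v/\beta)\big)\le\Big(\mathrm{Var}(Y)-\frac v\beta\Big)_+^{1/2}+o(1). \tag{1.5}$$

**Corollary 1.1** (Convergence to the free field and perfect screening). *Under the assumptions of Theorem 1, the following holds in probability with respect to $\xi$.*

1. *The statistics $Y$ associated with finitely many test functions $\varphi^1,\dots,\varphi^k$ converge jointly in law to a centered Gaussian vector with covariance $(\beta\mathsf c_3)^{-1}\int\nabla\varphi^i\cdot\nabla\varphi^j$.*
2. *Let $\nu=-\Delta\varphi_R/\mathsf c_3$. If $t\nu$ is added to the background, then for every $\psi\in C^3_c(B_1)$,*
$$\frac d{dt}\Big|_{t=0}\Big\langle\int\psi_R\,dX\Big\rangle-\int\psi_R\,\nu\to0 .$$

The second item says that, in linear response, the gas exactly compensates a slowly varying external charge.

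#### Comments on the assumptions

No regularity, periodicity or stationarity is required of $\mu$ or $\rho$. Nothing is assumed about the phase of the gas, which may be a fluid, a crystal or a glass. The variance depends neither on the background nor on the disorder.

For a smooth confining potential and a macroscopic test function, Theorem 1 applies after a random perturbation of the equilibrium density of amplitude $N^{-1/6+\varepsilon}$.

#### Comments on the results

By (1.5), convergence to the Gaussian in $d_2$ is equivalent to the Stillinger–Lovett sum rule, and the sum rule always holds as an inequality. For a uniform background such an inequality goes back to Mermin [Me], whose argument uses translation invariance. Theorem 2 shows that no bounded background can make the gas a dielectric when $d\ge3$. The restriction on the dimension is natural, in view of the Kosterlitz–Thouless phase of planar Coulomb systems [FS].

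#### What is not proved

We do not prove the central limit theorem for the gas without disorder. In that case Theorem 2 produces the Gaussian term and reduces the problem to showing that $W\to0$, which we leave open. In dimension four, our estimates show that the averaged variance of $Y$ stays bounded for fixed $\sigma$ (Proposition 6.1), but they do not identify its limit.

### 1.3. Method of proof

The function $\varphi_R$ is the potential of the charge $\nu=-\Delta\varphi_R/\mathsf c_d$. The transport method creates this charge by moving all the particles a little. We create it by moving about $R^{d/2-1}$ particles a long way, from the support of $\nu_-$ to that of $\nu_+$. This does not require the background to be smooth.

We first show that the electric potential has bounded oscillation in $L^p(\mathbb P)$ over the whole bulk, so that a jump of any length typically costs an energy of order one. The argument moves one particle and applies Jensen's inequality, in the spirit of Thoma's isotropic averaging [Th], and then uses the local laws.

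We then introduce a jump generator $\mathcal L$, which is not reversible, and the function $S$ defined by $\langle Sf\rangle=\langle\mathcal Lf\rangle$ for all $f$. This duality is a canonical form of the Georgii–Nguyen–Zessin formula [NZ]. Two jumps interact only through their Coulomb energy, and we deduce that

$$\mathcal LY\to v,\qquad \mathcal LS\to\beta v .$$

These are Stein's equations for $G=S/\beta$ and $W=Y-G$. Stein's method was applied to $\beta$-ensembles in [LLW], with a diffusion generator.

It remains to bound the variance from above. The excess $\beta\,\mathrm{Var}(Y)-v$ is the derivative of the mean potential when the background is shifted by $\nu$. If the background is random, we integrate this derivative by parts and apply the Cauchy–Schwarz inequality. This is the idea behind the Schwartz–Soffer inequality for random field models [SS]; see also [IM, AW]. Since the potential is bounded, the result is $O(R^{d/2-2}/\sigma)$, which tends to zero in dimension three. The lower bound in (1.5) holds for every realization of the disorder, and this turns the averaged estimate into a quenched one.

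### 1.4. Outline of the paper

Section 2 recalls the local laws and adapts them to (1.1). Section 3 proves the bound on the potential. Section 4 constructs and estimates the jump process. Theorem 2 is proved in Section 5, and Theorem 1 and its corollary in Section 6.

## 2. Preliminary results

Constants $C,c>0$ depend only on $d,\beta,\Lambda,\varphi$, and $C_p$ may also depend on $p$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. We take $R$ large, so that $L$ and $N$ are large too. Note that $\mu\le\Lambda^2$ everywhere and $\mu\ge\Lambda^{-2}$ in $\square_L$.

The electric potential is $h=\mathsf g*(X-\mu)$. For every compactly supported Lipschitz function $\zeta$,

$$\int\zeta\,d(X-\mu)=\frac1{\mathsf c_d}\int\nabla\zeta\cdot\nabla h. \tag{2.1}$$

### 2.1. Reduction to the thermal equilibrium measure

The results of [AS] concern the case in which the background and the reference density coincide. The next lemma reduces (1.1) to that case.

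**Lemma 2.1.** *There is a density $\mu_\beta$ of mass $N$, with $\Lambda^{-1}\rho\le\mu_\beta\le\Lambda\rho$, such that $\mathbb P$ is proportional to $e^{-\beta\mathsf F(X,\mu_\beta)}\mu_\beta^{\otimes N}$. The potential $\psi=\mathsf g*(\mu_\beta-\mu)$ satisfies $|\nabla\psi|\le C$.*

*Proof.* Among densities $u\rho$ of mass $N$ with $(2\Lambda)^{-1}\le u\le2\Lambda$, we minimize

$$\frac12\iint\mathsf g(x-y)\,d(u\rho-\mu)(x)\,d(u\rho-\mu)(y)+\frac1\beta\int\rho\,u\log u .$$

The admissible set is nonempty, and it is convex, closed and bounded in $L^2(\rho)$. The functional is convex and continuous there, since $\rho\in L^1\cap L^\infty$. Let $\mu_\beta$ be a minimizer. By the Euler–Lagrange condition, there is a constant $k$ such that $\mu_\beta/\rho$ equals $e^{-\beta(\psi-k)}$ truncated to the interval $[(2\Lambda)^{-1},2\Lambda]$.

Let $\zeta=(\psi-k-\beta^{-1}\log\Lambda)_+$. Where $\zeta>0$ and $\rho>0$ we have $\mu_\beta<\mu$. We test $-\Delta\psi=\mathsf c_d(\mu_\beta-\mu)$ against $\zeta$ minus its limit at infinity. As $\mu_\beta-\mu$ has mass zero, this gives

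$$\int|\nabla\zeta|^2=\mathsf c_d\int\zeta\,(\mu_\beta-\mu)\le0 .$$

So $\zeta$ is constant, and the constant is zero because the two masses agree. The symmetric argument gives the opposite bound, hence $|\psi-k|\le\beta^{-1}\log\Lambda$.

The truncation is therefore inactive, and $\mu_\beta=\rho e^{-\beta(\psi-k)}$ satisfies the stated bounds. Since $\psi-k$ and $\Delta\psi$ are bounded, so is $\nabla\psi$. Finally, $\mathsf F(X,\mu)-\mathsf F(X,\mu_\beta)-\sum_i\psi(x_i)$ does not depend on $X$, which identifies $\mathbb P$. ∎

### 2.2. Local laws

We use the following case of [AS, Proposition 5.1 and Lemma B.2], with $U=\mathbb R^d$ and $\Sigma=\square_L$. For fixed $\beta$, the distance to $\partial\Sigma$ required there is $o(N^{1/d})$.

**Proposition 2.2** ([AS]). *Let $\mu_\beta$ be a density of mass $N$, at most $\Lambda^2$ everywhere and at least $\Lambda^{-2}$ in $\square_L$, where $L\ge\Lambda^{-1}N^{1/d}$. There is $r_0\ge3$, depending only on $d,\beta,\Lambda$, such that the following holds for $N$ large. For every cube $\square\subset\square_L$ of side $r_0$ at distance at least $L/10$ from $\partial\square_L$, under the probability measure proportional to $e^{-\beta\mathsf F(X,\mu_\beta)}\mu_\beta^{\otimes N}$,*

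$$\Big\langle\exp\Big(c\,X(\square)+c\int_\square|\nabla h_{\mathsf r}|^2\Big)\Big\rangle\le C .$$

*Here $h_{\mathsf r}=\mathsf g*(X-\mu_\beta)-\sum_i\big(\mathsf g(\cdot-x_i)-\mathsf g(\mathsf r_i)\big)_+$, for certain configuration-dependent radii $\mathsf r_i\in(0,\frac14]$.*

The function $(\mathsf g-\mathsf g(r))_+$ is supported in $\overline B_r$, and its gradient has $L^1$ norm at most $Cr$. We place $Q_z$ at the center of a cube $\square$ as above and use Lemma 2.1. This gives, for every $p<\infty$ and every $Q_z$ meeting $B_{L/5}$,

$$\|n_z\|_p\le C_p,\qquad\text{where}\quad n_z:=1+X(Q_z)+\int_{Q_z}|\nabla h| . \tag{2.2}$$

This is the only input from [AS].

### 2.3. Moving one particle

A *jump* is a pair $e=(i,q)$ with $1\le i\le N$ and $q\in\mathbb R^d$. We denote by $p=x_i$ its starting point and by $X^e$ the configuration in which $x_i$ is replaced by $q$. With $h_i=h-\mathsf g(\cdot-x_i)$, its energy cost is

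$$\Delta(e)=\mathsf F(X^e,\mu)-\mathsf F(X,\mu)=h_i(q)-h_i(p).$$

Exchanging the variables $x_i$ and $q$ shows that, for every nonnegative or integrable $\Phi$,

$$\Big\langle\sum_i\int\Phi(X,X^e,p,q)\,\rho(q)\,dq\Big\rangle=\Big\langle\sum_i\int\Phi(X^e,X,q,p)\,e^{-\beta\Delta(e)}\rho(q)\,dq\Big\rangle. \tag{2.3}$$

Let $\bar h(x)$ be the average of $h$ over $B_1(x)$. Since $-\Delta h_i\ge-\mathsf c_d\Lambda^2$, the mean value inequality applies to $h_i$ up to a constant. Since also $\mathsf g$ is positive and locally integrable, we obtain

$$h_i(x_i)\ge\bar h(x_i)-C,\qquad h_i\le h. \tag{2.4}$$

## 3. The potential has bounded oscillation

**Proposition 3.1.** *For all $x,y\in B_{L/10}$ and $p<\infty$ we have $\|\bar h(x)-\bar h(y)\|_p\le C_p$.*

*Proof.* **Step 1: the potential at a particle is not too high.** Let $A\subset\mathbb R^d$ and apply (2.3) to $\Phi=\mathbf 1_{B_1(y)}(p)\mathbf 1_A(q)$. By (2.2),

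$$\Big\langle\sum_{x_i\in A}\int_{B_1(y)}e^{\beta(h_i(x_i)-h_i(q))}\rho(q)\,dq\Big\rangle=\big\langle X(B_1(y))\big\rangle\int_A\rho\le C|A| .$$

We have $\rho\ge\Lambda^{-1}$ on $B_1(y)$. Jensen's inequality in $q$ and (2.4) therefore give

$$\Big\langle\sum_{x_i\in A}e^{\beta(\bar h(x_i)-\bar h(y))}\Big\rangle\le C|A|. \tag{3.1}$$

**Step 2: tail bound.** Let $t$ be large and $r=\sqrt t$. Assume first that $r\le L/20$. If $\bar h(x)-\bar h(y)>t$, then one of the following three events occurs.

(a) *The ball $B_r(x)$ contains no particle.* We apply (2.1) to a bump function at scale $r$ and use $\mu\ge\Lambda^{-2}$. It follows that the average of $|\nabla h|$ over $B_r(x)$ is at least $cr$. By (2.2), this has probability at most $C_pr^{-p}$.

(b) *The oscillation of $\bar h$ over $B_r(x)$ exceeds $t/2$.* Since $|\nabla\bar h(x')|\le C\int_{B_1(x')}|\nabla h|$, one of $Cr^d$ cells must satisfy $n_z\ge ct/r=cr$. This has probability at most $C_pr^{d-p}$.

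(c) *Some particle $x_i\in B_r(x)$ satisfies $\bar h(x_i)-\bar h(y)>t/2$.* By (3.1), this has probability at most $Cr^de^{-\beta t/2}$.

If instead $r>L/20$, we integrate $\nabla\bar h$ along the segment $[x,y]$ and get $\|\bar h(x)-\bar h(y)\|_p\le C_pL\le C_p\sqrt t$. The probability is then at most $C_pt^{-p/2}$.

In all cases $\mathbb P(\bar h(x)-\bar h(y)>t)$ decays faster than any power of $t$, uniformly. Exchanging $x$ and $y$ completes the proof. ∎

Combining the proposition with (2.2) and Poincaré's inequality, we find that for every $Q_z$ meeting $B_{3R}$,

$$\|H_z\|_p\le C_p,\qquad\text{where}\quad H_z:=\sup_{Q_z}|\bar h-\bar h(0)|+\int_{Q_z}|h-\bar h(0)|. \tag{3.2}$$

In particular, if $f$ is a deterministic bounded function supported in $B_{2R}$ with $\int f=0$, then

$$\Big\|\int hf\Big\|_2\le CR^d\sup|f|. \tag{3.3}$$

## 4. Long jumps

### 4.1. Definition of the process

We set

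$$\alpha=R^{1-\frac d2},\qquad D=B_{2R},\qquad \nu=-\frac{\Delta\varphi_R}{\mathsf c_d},\qquad M=\int\nu_+=\int\nu_- .$$

Then $\alpha^2=R^{2-d}$, $\alpha\le R^{-1/2}$, and

$$\mathsf g*\nu=\varphi_R,\quad\int\varphi_R\nu=v,\quad|\varphi_R|\le C\alpha,\quad|\nu|+R|\nabla\nu|\le C\alpha R^{-2},\quad c\le\alpha M\le C. \tag{4.1}$$

Particles should be removed with density $\nu_-$. Since $\mu$ is rough, we normalize the removal rate at the intermediate scale $\ell=\sqrt R$. Let $\chi$ be a smooth even probability density supported in $B_1$, let $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$, and define

$$s=\chi_\ell*\Big(\frac{\nu_-}{\chi_\ell*\mu}\Big),\qquad\kappa(p,q)=\frac{s(p)\,\nu_+(q)}{M\rho(q)} .$$

The function $s$ is supported in $D$, and

$$\int s\,d\mu=M,\qquad s+\ell|\nabla s|\le C\alpha R^{-2},\qquad0\le\kappa\le C\alpha R^{-d-2}\,\mathbf 1_{D\times D}. \tag{4.2}$$

Very costly jumps will be rejected. Let $T=R^{1/8}$ and

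$$\theta(t)=\frac T{T+e^{\beta t}},\qquad\theta^*(t)=e^{-\beta t}\theta(-t)=\frac T{1+Te^{\beta t}} .$$

Both functions and their first two derivatives are bounded by $CT$, and

$$\theta'=-\beta\theta(1-\theta),\qquad(\theta^*)'(t)=-\beta\,\theta^*(t)\,\theta(-t). \tag{4.3}$$

Let $dm(e)$ be the product of the counting measure on $\{i:x_i\in D\}$ with $\mathbf 1_D(q)\rho(q)\,dq$. The outgoing and incoming rates of a jump $e$ are

$$a(e)=\kappa(p,q)\,\theta(\Delta(e)),\qquad b(e)=\kappa(q,p)\,\theta^*(\Delta(e)).$$

The cost $\Delta$ changes sign when a jump is reversed, so (2.3) becomes

$$\Big\langle\int a(e)\,\Phi(X,X^e,p,q)\,dm\Big\rangle=\Big\langle\int b(e)\,\Phi(X^e,X,q,p)\,dm\Big\rangle. \tag{4.4}$$

For a bounded deterministic weight $w$ on $D\times D$, we define

$$\mathcal L_wf(X)=\int a(e)\,w(p,q)\big(f(X^e)-f(X)\big)\,dm,\qquad S_w(X)=\int\big(b(e)\,w(q,p)-a(e)\,w(p,q)\big)\,dm .$$

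We write $\mathcal L$ and $S$ when $w=1$. The function $S_w$ is bounded, and by (4.4), for every bounded $f$,

$$\langle S_wf\rangle=\langle\mathcal L_wf\rangle. \tag{4.5}$$

### 4.2. Elementary bounds

Let

$$\mathcal K=1+\Big(R^{-d}\sum_{Q_z\cap B_{3R}\ne\emptyset}n_z^{2d}\Big)^{\frac1{2d}},\qquad\gamma_j(x)=(1+|x|)^{j-d}.$$

By (2.2), all moments of $\mathcal K$ are bounded. Let $\lambda=X+(1+|\nabla h|)\,dy$. Hölder's inequality on the unit cells, with exponents $2d$ and $2d/(2d-1)$, gives for $x\in D$, $1\le j\le d$ and $1\le r\le4R$,

$$\int_{D\cap B_r(x)}\gamma_j(x-y)\,d\lambda(y)\le C\mathcal K\,R^{1/2}r^{j-1/2}. \tag{4.6}$$

Write $\hat\kappa(e)=\kappa(p,q)+\kappa(q,p)$. From (4.2) and (4.6) we obtain, uniformly in $x\in D$ and for $j=1,2$,

$$\int\hat\kappa\,dm\le\frac{C\mathcal K}\alpha,\qquad\int\hat\kappa(e)\big(\gamma_j(x-p)+\gamma_j(x-q)\big)\,dm\le C\mathcal K\alpha R^{j-2}. \tag{4.7}$$

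If $j=2$ and each of the two terms is restricted to distances at most $\varepsilon R$, where $1/R\le\varepsilon\le1$, the last bound improves to $C\mathcal K\alpha\varepsilon^{3/2}$.

### 4.3. The charge carried by the jumps

Let $\mathcal R=\int\kappa(p,q)\big(1-\theta(\Delta(e))\big)\,dm$ be the total rate of rejected jumps.

**Lemma 4.1.** *We have $\|\alpha\mathcal R\|_2\to0$.*

*Proof.* By (2.4), $\Delta(e)\le h(q)-\bar h(p)+C$. Hence, by (2.2) and (3.2),

$$\Big\langle\int\Delta_+\,dm\Big\rangle\le C\sum_{z,z'}\big\langle n_z(1+H_z+H_{z'})\big\rangle\le CR^{2d},$$

where the sum runs over cells meeting $D$. Distinguishing whether $e^{\beta t}\le\sqrt T$ or not, we see that

$$1-\theta(t)\le T^{-1/2}+\frac{2\beta t_+}{\log T} .$$

With (4.2) this gives $\langle\alpha\mathcal R\rangle\le C/\log R$. Since $\alpha\mathcal R\le C\mathcal K$ by (4.7), the convergence also holds in $L^2$. ∎

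Let $\tilde{\mathsf g}=\min(\mathsf g,1)$, so that $\tilde{\mathsf g}\le C\gamma_2$ and $|\nabla\tilde{\mathsf g}|\le C\gamma_1$. The potential created by the jumps per unit time is

$$U(x)=\int a(e)\big(\tilde{\mathsf g}(x-q)-\tilde{\mathsf g}(x-p)\big)\,dm .$$

By (4.7), $\sup_D|U|\le C\mathcal K\alpha$. We will also use that $\mathsf g-\tilde{\mathsf g}$ is integrable, so that

$$|\tilde{\mathsf g}*\nu-\varphi_R|\le C\alpha R^{-2}. \tag{4.8}$$

**Lemma 4.2.** *We have $\big\|\alpha^{-1}\sup_D|U-\varphi_R|\big\|_2\to0$.*

*Proof.* **Step 1: no rejection.** Let $U^0$ be defined as $U$, with $\theta$ replaced by $1$. Fix $x\in D$ and let $f=\tilde{\mathsf g}(x-\cdot)$. Then

$$U^0(x)=\frac{\int s\,dX}M\int f\nu_+-\int fs\,dX .$$

By (2.1), (4.2) and (4.6),

$$\Big|\int s\,dX-M\Big|\le\frac{C\mathcal KM}\ell,\qquad\Big|\int fs\,d(X-\mu)\Big|\le C\mathcal K\alpha R^{-2}\Big(\frac{R^2}\ell+R\Big)\le\frac{C\mathcal K\alpha}\ell .$$

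By the definition of $s$,

$$\int fs\,d\mu-\int f\nu_-=\int\frac{\nu_-(y)}{\chi_\ell*\mu(y)}\int\chi_\ell(y-p)\big(f(p)-f(y)\big)\mu(p)\,dp\,dy .$$

The absolute value of this quantity is at most $C\alpha R^{-2}\ell\int_D|\nabla f|\le C\alpha\ell/R$. Since $\int f\nu_+\le C\alpha$ and $\ell=\sqrt R$, we conclude with (4.8) that

$$\sup_D|U^0-\varphi_R|\le C\mathcal K\alpha R^{-1/2}.$$

**Step 2: the rejected jumps.** In the integral defining $U^0-U$, we separate distances to $x$ smaller and larger than $\varepsilon R$. By the improved form of (4.7),

$$\sup_D|U^0-U|\le C\mathcal K\alpha\varepsilon^{3/2}+C(\varepsilon R)^{2-d}\mathcal R=C\alpha\big(\mathcal K\varepsilon^{3/2}+\varepsilon^{2-d}\alpha\mathcal R\big).$$

We let $R\to\infty$, using Lemma 4.1, and then $\varepsilon\to0$. ∎

### 4.4. The effect of one jump on $S$

For two jumps $e,e'$ with endpoints $(p,q)$ and $(p',q')$, we set

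$$\tilde\delta(e,e')=\tilde{\mathsf g}(q'-q)-\tilde{\mathsf g}(q'-p)-\tilde{\mathsf g}(p'-q)+\tilde{\mathsf g}(p'-p).$$

We denote by $\delta(e,e')$ the same expression with $\mathsf g$ in place of $\tilde{\mathsf g}$.

**Lemma 4.3.** *For almost every jump $e$ with $p,q\in D$,*

$$|S_w(X^e)-S_w(X)|\le CT\mathcal K\alpha\sup|w|, \tag{4.9}$$

$$S(X^e)-S(X)=-\beta\int\Big(b\,\theta(-\Delta)-a\,\big(1-\theta(\Delta)\big)\Big)(e')\;\tilde\delta(e,e')\,dm(e')+O\Big(\frac{T\mathcal K\alpha}R\Big). \tag{4.10}$$

*Moreover,*

$$\langle S_w^2\rangle\le CT\sup|w|^2. \tag{4.11}$$

*Proof.* We may assume that $|w|\le1$. Write $e=(i,q)$, and consider the integral over $e'=(j,q')$ which defines $S_w$.

By (4.2), the term $j=i$ contributes $O(T\alpha R^{-2})$, both before and after the jump $e$.

If $j\ne i$, the jump $e$ leaves $p'$ and $q'$ unchanged and replaces $\Delta(e')$ by $\Delta(e')+\delta(e,e')$. We claim that, for $\vartheta\in\{\theta,\theta^*\}$ and all $t$,

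$$|\vartheta(t+\delta)-\vartheta(t)-\vartheta'(t)\tilde\delta|\le CT\sum_{x\in\{p,q\}}\ \sum_{x'\in\{p',q'\}}\gamma_1(x-x').$$

If one of the four distances $|x-x'|$ is at most $1$, this holds because the left side is at most $CT$. Otherwise $\delta=\tilde\delta$, and the claim follows from Taylor's formula and the bound $\tilde{\mathsf g}^2\le C\gamma_1$, which holds because $d\ge3$.

We integrate the claim against $\hat\kappa\,dm(e')$ and use (4.7) with $j=1$. This gives

$$S_w(X^e)-S_w(X)=\int\Big(\kappa(q',p')w(q',p')(\theta^*)'(\Delta(e'))-\kappa(p',q')w(p',q')\theta'(\Delta(e'))\Big)\tilde\delta(e,e')\,dm(e')+O\Big(\frac{T\mathcal K\alpha}R\Big).$$

Here the index $j=i$ has been restored in the integral, at a cost $O(T\alpha R^{-2})$. Now (4.9) follows from (4.7) with $j=2$, and (4.10) follows from (4.3).

Finally, by (4.5), (4.7) and (4.9),

$$\langle S_w^2\rangle=\langle\mathcal L_wS_w\rangle\le CT\langle\mathcal K^2\rangle\le CT. \qquad∎$$

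## 5. The Gaussian component: proof of Theorem 2

We call a random variable *negligible* if its $L^1(\mathbb P)$ norm tends to zero as $R\to\infty$, uniformly under (1.2)–(1.3). All the limits in Section 4 are uniform in this sense.

**Proposition 5.1.** *The variables $\mathcal LY-v$ and $\mathcal LS-\beta v$ are negligible.*

*Proof.* **Step 1: the linear statistic.** We have

$$\mathcal LY=\int a(e)\big(\varphi_R(q)-\varphi_R(p)\big)\,dm .$$

By (4.7) and (4.8), replacing $\varphi_R$ by $\tilde{\mathsf g}*\nu$ changes this by $O(\mathcal KR^{-2})$. After the replacement, the integral equals $\int U\nu$. Since $\int|\nu|\le C/\alpha$, Lemma 4.2 shows that $\int U\nu-\int\varphi_R\nu$ is negligible, and $\int\varphi_R\nu=v$.

**Step 2: a formula for $\mathcal LS$.** We integrate (4.10) against $a(e)\,dm(e)$, and use that $\int a(e)\tilde\delta(e,e')\,dm(e)=U(q')-U(p')$. After renaming $e'$ as $e$, we obtain

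$$\mathcal LS=\beta\int\Big(b\,\theta(-\Delta)-a\,\big(1-\theta(\Delta)\big)\Big)\big(U(p)-U(q)\big)\,dm+O\Big(\frac{T\mathcal K^2}R\Big).$$

The error term is negligible. The term containing $a$ is bounded by $C\mathcal K\alpha\mathcal R$, so it is negligible by Lemma 4.1.

**Step 3: the incoming jumps.** We treat the term containing $b$ by three successive replacements. The rate $b$ may exceed $\kappa$ by a factor $T$, so we use duality rather than pointwise bounds.

First, $\int b\,dm=S+\int a\,dm$. By (4.7) and (4.11),

$$\Big\|\alpha\int b\,dm\Big\|_2\le C\alpha\sqrt T+C\le C .$$

By Lemma 4.2 and the Cauchy–Schwarz inequality, we may therefore replace $U$ by $\varphi_R$, up to a negligible error.

Second, (4.4) gives

$$\Big\langle\int b\,\big(1-\theta(-\Delta)\big)\,dm\Big\rangle=\Big\langle\int a\,\big(1-\theta(\Delta)\big)\,dm\Big\rangle\le\langle\mathcal R\rangle .$$

Since $|\varphi_R|\le C\alpha$, Lemma 4.1 allows us to replace $\theta(-\Delta)$ by $1$.

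Third, for the weight $w(p,q)=\varphi_R(q)-\varphi_R(p)$, the definition of $S_w$ reads

$$\int b(e)\big(\varphi_R(p)-\varphi_R(q)\big)\,dm=S_w+\mathcal LY .$$

By (4.11), $\|S_w\|_2\le C\alpha\sqrt T\to0$. Thus $\mathcal LS-\beta\mathcal LY$ is negligible, and we conclude by Step 1. ∎

*Proof of Theorem 2.* We set $G=S/\beta$ and $W=Y-G$. Both are centered, by (4.5) with $f=1$. By Proposition 5.1, $\mathcal LG-v$ and $\mathcal LW$ are negligible. Hence, by (4.5),

$$\beta\langle G^2\rangle=\langle\mathcal LG\rangle\to v,\qquad\beta\langle GW\rangle=\langle\mathcal LW\rangle\to0 .$$

This proves the second item.

For the first item, let $f=e^{\mathrm i(tG+uW)}$. By (4.1) and (4.9), one jump changes $G$ and $W$ by at most $CT\mathcal K\alpha$. By (4.7), the total rate of jumps is at most $C\mathcal K/\alpha$. Taylor's formula then gives

$$\big|\mathcal Lf-\mathrm if\,(t\mathcal LG+u\mathcal LW)\big|\le C(t^2+u^2)\,T^2\alpha\,\mathcal K^3,$$

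and $T^2\alpha\le R^{-1/4}$. Let $\Psi(t,u)=\langle f\rangle$. Using (4.5) once more,

$$\partial_t\Psi=\frac{\mathrm i}\beta\langle Sf\rangle=\frac{\mathrm i}\beta\langle\mathcal Lf\rangle=-\frac v\beta\,t\,\Psi+o(1)\,(1+t^2+u^2),$$

where $o(1)$ is uniform in $t$ and $u$. Integrating this differential equation from $0$ to $t$ proves the first item.

Taking $u=0$, we see that $G$ converges in law to $\mathcal N(0,v/\beta)$. Its second moment converges as well, so the convergence holds in $d_2$. Finally,

$$\mathrm{Var}(Y)=\frac v\beta+\langle W^2\rangle+o(1),\qquad d_2\big(\mathrm{Law}(Y),\mathrm{Law}(G)\big)\le\|W\|_2 ,$$

and (1.5) follows. ∎

## 6. Averaging over the disorder: proof of Theorem 1

Since $\sigma\le(4\Lambda^2)^{-1}$, we have $\frac12\mu\le\mu^\xi\le\frac32\mu$. Thus $(\rho,\mu^\xi)$ satisfies (1.2)–(1.3) with $2\Lambda$ in place of $\Lambda$, and all the previous results hold for $\mathbb P_\xi$, uniformly in $\xi$. In this section $h=\mathsf g*(X-\mu^\xi)$, the symbols $\langle\cdot\rangle$ and $\mathrm{Var}$ refer to $\mathbb P_\xi$, and constants may also depend on $I$.

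Let $\nu_z=\int_{Q_z}\nu$, let $\bar\nu=\sum_z\nu_z\mathbf 1_{Q_z}$, and set $\bar Y=\int h\bar\nu$.

**Proposition 6.1.** *For every $d\ge3$,*

$$\Big|\mathbb E\,\mathrm{Var}(\bar Y)-\frac v\beta\Big|\le\frac{C\,R^{\frac d2-2}}\sigma\qquad\text{and, for every }\xi,\qquad\mathrm{Var}(Y-\bar Y)\le CR^{d-4}.$$

*Proof.* **Step 1: discretization.** Up to an additive constant, $Y=\int h\nu$. Both $\nu$ and $\bar\nu$ have integral zero, and by (4.1) we have $|\bar\nu|\le C\alpha R^{-2}$ and $|\nu-\bar\nu|\le C\alpha R^{-3}$. Hence (3.3) gives

$$|\langle\bar Y\rangle|\le CR^{\frac d2-1},\qquad\Big\|\int h\,(\nu-\bar\nu)\Big\|_2\le CR^{\frac d2-2}. \tag{6.1}$$

This proves the second assertion. Moreover, $\bar v=\int\bar\nu\,(\mathsf g*\bar\nu)$ satisfies

$$|\bar v-v|\le\sup|\mathsf g*(\nu+\bar\nu)|\int|\nu-\bar\nu|\le\frac CR .$$

**Step 2: the response identity.** Let $\partial=\sigma^{-1}\sum_z\nu_z\,\partial/\partial\xi_z$. Since $\sum_z\nu_z=0$, we have $\partial\bar\xi=0$, and therefore $\partial\mu^\xi=\bar\nu$. For a fixed configuration $X$, it follows that

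$$\partial\,\mathsf F(X,\mu^\xi)=-\bar Y,\qquad\partial\bar Y=-\bar v .$$

The function $\xi\mapsto\langle\bar Y\rangle$ is smooth, and $\rho$ does not depend on $\xi$. Hence

$$\partial\langle\bar Y\rangle=\beta\,\mathrm{Var}(\bar Y)-\bar v .$$

**Step 3: integration by parts.** The variables $\eta_z=\pi'(\xi_z)/\pi(\xi_z)$ are independent and centered, with variance $I$. Integrating by parts in each $\xi_z$, we find

$$\beta\,\mathbb E\,\mathrm{Var}(\bar Y)-\bar v=-\frac1\sigma\,\mathbb E\Big[\langle\bar Y\rangle\sum_z\nu_z\eta_z\Big].$$

We have $\sum_z\nu_z^2\le CR^d\alpha^2R^{-4}=CR^{-2}$. By the Cauchy–Schwarz inequality and (6.1), the right side is at most $CR^{\frac d2-2}/\sigma$ in absolute value. Together with $|\bar v-v|\le C/R$, this proves the first assertion. ∎

*Proof of Theorem 1.* Let $d=3$ and $\sigma\sqrt R\ge1$. By Proposition 6.1 and the triangle inequality for the seminorm $(\mathbb E\,\mathrm{Var})^{1/2}$,

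$$\Big|\mathbb E\,\mathrm{Var}(Y)-\frac v\beta\Big|\le\frac C{\sigma\sqrt R}\to0 .$$

By the first inequality in (1.5), the negative part of $\mathrm{Var}(Y)-v/\beta$ tends to zero uniformly in $\xi$. Its positive part therefore tends to zero in mean, which gives $\mathbb E|\mathrm{Var}(Y)-v/\beta|\to0$. Squaring the second inequality in (1.5) and averaging over $\xi$ gives the convergence in $d_2$. ∎

*Proof of Corollary 1.1.* The map $\varphi\mapsto Y$ is linear. The first item follows from Theorem 1, applied to linear combinations of the $\varphi^i$, and the Cramér–Wold theorem.

For the second item, the derivative in question equals $\beta\,\mathrm{Cov}\big(\int\psi_R\,dX,\int\varphi_R\,dX\big)$. By Theorem 1 and polarization, it converges in probability to $\mathsf c_3^{-1}\int\nabla\psi\cdot\nabla\varphi$, which equals $\int\psi_R\,\nu$. ∎
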